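# Stability of heat kernels for arbitrary symmetric Dirichlet forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a stability theorem for heat semigroups that needs no assumption on the geometry of the space. If the diffusion, jump and killing parts of two regular symmetric Dirichlet forms agree up to a factor $\Lambda$, then
$$\langle P_tf,g\rangle^{\Lambda}\le \langle P'_tf,g\rangle\le \langle P_tf,g\rangle^{1/\Lambda}$$
for all $t>0$ and all non-negative $f,g$ of unit $L^2$ norm. The exponents are optimal. The proof rests on an exact characterization of the semigroup by time-dependent cut-off Sobolev inequalities. As a consequence, on all graphs of bounded degree the heat kernel is invariant under rough isometries up to powers, on and off the diagonal.

For jump processes satisfying the parabolic Harnack inequality, we obtain two-sided heat kernel estimates at all times and distances, whatever the jumping kernel. These give stability up to constants in size and time. An example shows that this stronger stability can fail if one condition in the characterization of the Harnack inequality is dropped.

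## 1 Introduction and Main Results

### 1.1 Setting

We work on a locally compact separable metric space $(M,d)$ carrying a Radon measure $\mu$ of full support. Let $(\mathcal E,\mathcal F)$ be a regular symmetric Dirichlet form on $L^2(M;\mu)$, with generator $\mathcal L$, semigroup $\{P_t\}$ and resolvent $\{G_\lambda\}$. Elements of $\mathcal F$ are taken quasi-continuous, and $\mathcal F_b=\mathcal F\cap L^\infty$. The Beurling–Deny formula [FOT, Theorem 4.5.2] reads
$$
\mathcal E(u,v)=\int d\Gamma_c(u,v)+\iint (u(x)-u(y))(v(x)-v(y))\,J(dx,dy)+\int uv\,dk. \tag{1.1}
$$
Here $\Gamma_c$ is the energy measure of the strongly local part, $J$ is the jumping measure and $k$ is the killing measure. The associated Hunt process $X$ can start from any point of a set $M_0$ whose complement is properly exceptional. We write $p(t,x,y)$ for the heat kernel when it exists, and $V(x,r)=\mu(B(x,r))$.

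The stability problem asks how much of the behaviour of $P_t$ survives when the coefficients in (1.1) change by bounded factors. Aronson [A] answered it for Brownian motion. Gaussian estimates on manifolds were shown to be stable by Grigor'yan [G1] and Saloff-Coste [SC1], and sub-Gaussian estimates by Barlow and Bass [BB]. For jump processes, following [CK], Chen, Kumagai and Wang [CKW1] proved the stability of
$$
p(t,x,y)\asymp \frac1{V(x,\phi^{-1}(t))}\wedge\frac{t}{V(x,d(x,y))\,\phi(d(x,y))}. \tag{1.2}
$$
They characterized (1.2) by bounds on $J$ and a cut-off Sobolev inequality $\mathrm{CSJ}(\phi)$; see also [GHH, MS]. Eriksson-Bique [EB] and Murugan [M] have since replaced the cut-off Sobolev inequality by a capacity bound in the two-sided theorems. For sub-Gaussian upper bounds alone, this replacement is impossible [GSYZ]. Other classes of jumping kernels are treated in [BKKL, CKK, CKW3, Ka, KKK].

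Each of these results concerns a prescribed shape of estimate on a space with volume doubling. Much less is known on general spaces:

- Uniform on-diagonal upper bounds of regular decay are stable [CKS, Co].
- The decay of the return probability on Cayley graphs is stable [PS].
- For local forms, Varadhan's formula [HR, AH] controls the limit $t\to0$.
- The Liouville property [L] and mixing times [DP] are not stable.

We answer two questions. First, is there a two-sided stability theorem valid for every symmetric Dirichlet form and all times? Second, the parabolic Harnack inequality for jump processes is strictly weaker than (1.2), as pointed out in [CKW1]. What two-sided estimate does it imply, and is the whole heat kernel then stable?

### 1.2 Heat kernel

For non-negative, non-zero $f,g\in L^2(M;\mu)$, put
$$
H(t)=H(t;f,g)=\frac{\langle P_tf,g\rangle}{\|f\|_2\|g\|_2}\in[0,1].
$$
For a Markov chain with counting measure, $H(t;\mathbf 1_x,\mathbf 1_y)$ is the transition probability from $x$ to $y$. Objects attached to a second regular Dirichlet form $\mathcal E'$ carry a prime.

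**Definition 1.1.** Let $\Lambda\ge1$. The forms $\mathcal E$ and $\mathcal E'$ are *$\Lambda$-comparable* if $\mathcal F'=\mathcal F$ and, as measures,
$$
\Lambda^{-1}\Gamma_c(u,u)\le\Gamma_c'(u,u)\le\Lambda\Gamma_c(u,u)\quad(u\in\mathcal F),
$$
$$
\Lambda^{-1}J\le J'\le\Lambda J,\qquad \Lambda^{-1}k\le k'\le\Lambda k .
$$

For $\psi\in\mathcal F_b$ and $0\le u\in\mathcal F_b$, define the weighted energy
$$
Q(\psi;u)=\int u^2\,d\Gamma_c(\psi,\psi)+2\iint u(x)u(y)\big[\cosh(\psi(x)-\psi(y))-1\big]J(dx,dy).
$$

**Definition 1.2.** A *weight* on $[0,t]$ is a continuous map $s\mapsto\psi_s\in L^2(M;\mu)$ that is $C^1$ on $(0,t)$, with $\sup_s\|\psi_s\|_\infty<\infty$ and $\psi_s\in\mathcal F$ for $0<s<t$. It satisfies the *parabolic cut-off Sobolev inequality* $\mathrm{PCS}$ if
$$
Q(\psi_s;u)+\int u^2\,\partial_s\psi_s\,d\mu\le\mathcal E(u,u)\qquad\text{for all }0<s<t,\ \ 0\le u\in\mathcal F_b. \tag{1.3}
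$$

Like $\mathrm{CSJ}(\phi)$, this bounds the energy of $\psi$, weighted by $u$, by the energy of $u$ and a term of order zero. It involves neither a metric nor a scale function.

Our main theorem is as follows.

**Theorem 1.3.** *Let $\mathcal E$ and $\mathcal E'$ be $\Lambda$-comparable. Let $t>0$, and let $f,g\in L^2(M;\mu)$ be non-negative and non-zero.*

*(1) We have*
$$
H(t;f,g)^{\Lambda}\le H'(t;f,g)\le H(t;f,g)^{1/\Lambda}. \tag{1.4}
$$

*(2) Suppose instead that $P'_t$ and $H'$ are defined on $L^2(M;\mu')$, where $\Lambda^{-1}\mu\le\mu'\le\Lambda\mu$. Then*
$$H'(t;f,g)\le 6\Lambda^{5/2}\,H(t;f,g)^{1/(36\Lambda^2)},$$
*and the same holds with $H$ and $H'$ exchanged.*

It is derived from the following exact characterization.

**Theorem 1.4.** *For every regular symmetric Dirichlet form, every $t>0$ and all non-negative $f,g\in L^2(M;\mu)$,*
$$
\langle P_tf,g\rangle=\inf\Big\{\|e^{\psi_0}f\|_2\,\|e^{-\psi_t}g\|_2:\ \psi\text{ is a weight on }[0,t]\text{ satisfying }\mathrm{PCS}\Big\}. \tag{1.5}
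$$

**Remark 1.5.**

(i) No volume condition, Poincaré inequality, conservativeness or existence of a heat kernel is assumed. The measure $J$ may be singular.

(ii) The exponents in (1.4) are optimal. Take $\mathcal E'=\Lambda^{\pm1}\mathcal E$. Equality holds on one side if $f=g$ is a non-negative eigenfunction with non-zero eigenvalue. For Brownian motion and indicators of two separated balls, the exponents are attained as $t\to0$. This loss of a power is already present in Gaussian estimates, as the change of the constant in the exponent.

(iii) The upper bound in (1.4) uses only $\mathcal F'=\mathcal F$, $\Gamma'_c\le\Lambda\Gamma_c$, $J'\le\Lambda J$, and the inequality of quadratic forms $\mathcal E'\ge\Lambda^{-1}\mathcal E$.

The space itself may also be changed. Let $G_1,G_2$ be infinite connected graphs with degrees at most $N$ and graph distances $d_1,d_2$. Let $p_i(t,x,y)$ be the transition probability of the walk on $G_i$ that crosses each adjacent edge at rate one. A map $\pi:G_1\to G_2$ is a *rough isometry* with constant $L\ge1$ if every vertex of $G_2$ is within distance $L$ of $\pi(G_1)$ and
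$$L^{-1}d_1(x,y)-L\le d_2(\pi x,\pi y)\le Ld_1(x,y)+L .$$

**Theorem 1.6.** *For such a rough isometry there are $C,\theta>0$, depending only on $N$ and $L$, such that for all $t\ge1$ and $x,y\in G_1$,*
$$
C^{-1}p_2(t,\pi x,\pi y)^{1/\theta}\le p_1(t,x,y)\le C\,p_2(t,\pi x,\pi y)^{\theta}.
$$

For example, the property $-\log p(t,x,x)\asymp t^a$ at a given vertex is a rough isometry invariant of all bounded degree graphs. For Cayley graphs this follows from [PS].

We turn to the second question, in the setting of [CKW1]. Assume that balls are relatively compact and that $\phi$ is an increasing homeomorphism of $[0,\infty)$ with $\phi(1)=1$. Assume also that there are positive constants $c,\alpha_i,\beta_i$ such that, for $x\in M$ and $0<r\le R$,
$$
c^{-1}\Big(\frac Rr\Big)^{\alpha_1}\le\frac{V(x,R)}{V(x,r)}\le c\Big(\frac Rr\Big)^{\alpha_2},\qquad
c^{-1}\Big(\frac Rr\Big)^{\beta_1}\le\frac{\phi(R)}{\phi(r)}\le c\Big(\frac Rr\Big)^{\beta_2}. \tag{1.6}
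$$

**Definition 1.7.** The *parabolic Harnack inequality* $\mathrm{PHI}(\phi)$ holds if there are $0<C_1<C_2<C_3<C_4$, $C_5>1$ and $C_6$ with the following property. Every globally non-negative function $u$ that is caloric in a cylinder $(t_0,t_0+\phi(C_4R))\times B(x_0,C_5R)$ satisfies
$$\operatorname{ess\,sup}_{Q_-}u\le C_6\operatorname{ess\,inf}_{Q_+}u,$$
where
$$
Q_-=(t_0+\phi(C_1R),\,t_0+\phi(C_2R))\times B(x_0,R),\qquad Q_+=(t_0+\phi(C_3R),\,t_0+\phi(C_4R))\times B(x_0,R).
$$

For a pure jump form ($\Gamma_c=0$ and $k=0$), $\mathrm{PHI}(\phi)$ implies that $J$ has a density $J(x,y)$; see Theorem 7.1. Define
$$
S_rf(x)=\frac1{V(x,r)}\int_{B(x,r)}f\,d\mu,\qquad T_rf(x)=S_rf(x)+\phi(r)\int_{B(x,r)^c}J(x,y)f(y)\,\mu(dy).
$$
For $\delta\in(0,1]$, set
$$
\Phi_\delta(t,x,y)=\frac1{V(y,\phi^{-1}(t))}\ \sup_{n\ge1}\ \delta^n\,\big(T_{\phi^{-1}(t/n)}\big)^n\mathbf 1_{B(y,\phi^{-1}(t))}(x).
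$$
Thus time is divided into $n$ equal parts. In each part the process either spreads over a ball or makes one longer jump, and the best $n$ is chosen.

**Definition 1.8.** Condition $\mathrm{HK}(\phi,J)$ holds if, for every sufficiently small $\delta>0$, there are $c_1,\dots,c_4>0$ such that for all $t>0$, $y\in M$ and almost all $x$,
$$
c_1\Phi_\delta(c_2t,x,y)\le p(t,x,y)\le c_3\Phi_\delta(c_4t,x,y). \tag{1.7}
$$

**Theorem 1.9.** *Assume (1.6). For a pure jump form, $\mathrm{PHI}(\phi)\Longrightarrow\mathrm{HK}(\phi,J)$.*

**Corollary 1.10.** *Assume (1.6), and let $\mathcal E$ be a pure jump form satisfying $\mathrm{PHI}(\phi)$.*

*(1) If $\mathcal E'$ is another such form, the following are equivalent:*

- *(a) $J'\le\Lambda J$ for some $\Lambda$;*
- *(b) there are $C,K$ such that $p'(t,x,y)\le Cp(Kt,x,y)$ for all $t,x,y$.*

*(2) If $\mathcal E'$ is $\Lambda$-comparable to $\mathcal E$, then there are $C,K$ such that for all $t,x,y$,*
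$$
C^{-1}p(t/K,x,y)\le p'(t,x,y)\le Cp(Kt,x,y). \tag{1.8}
$$

**Remark 1.11.** When $J(x,y)\asymp 1/(V(x,d(x,y))\phi(d(x,y)))$, the term $n=1$ of $\Phi_\delta$ is comparable to the right side of (1.2). Theorem 1.9 also allows anisotropic, exponentially decaying and finite range kernels.

Corollary 1.10 contains the stability of (1.2) under bounded perturbations. It is not an independent proof of that result, since we use the characterization of $\mathrm{PHI}(\phi)$ in [CKW2]. Example 6.2 shows that (1.8) can fail if the condition $\mathrm{UJS}$ is removed from that characterization.

Several ideas below have precedents. Exponential weights go back to Aronson [A], Davies [D] and, for jump processes, [CKS]. Lemma 3.1 is a version of the integral maximum principle [G2]. Such weights were combined with cut-off Sobolev inequalities in [MS]. Obtaining form inequalities from positive solutions is the classical ground state argument; see [Ag].

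The weight we use is the phase function of a Schrödinger bridge. Formula (1.5) can be viewed as dual to the action formulas known for smooth diffusions [CGP, GLR] and finite Markov chains [MPR]. For $\mathcal E'=c\mathcal E$, one half of (1.4) is the continuous time form of the Blakley–Dixon inequality proved by Sağlam [Sa]. We have not found the comparison (1.4) in the literature.

Section 2 contains two computations with Dirichlet forms. Theorem 1.4 is proved in Section 3, and Theorems 1.3 and 1.6 in Section 4. Section 5 proves Theorem 1.9 and Corollary 1.10 by a separate, probabilistic argument. Section 6 gives an application to manifolds and the counterexample. The Appendix states the results on jump processes that we quote. The letters $c,C$ denote positive constants that may vary between occurrences.

## 2 Preliminaries

Let $\Theta$ be a smooth function of finitely many variables with $\Theta(0)=0$. We use two standard facts.

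- If $u_1,\dots,u_n\in\mathcal F_b$, then $\Theta(u_1,\dots,u_n)\in\mathcal F_b$, and $\Gamma_c$ obeys the chain rule [FOT, Theorem 3.2.2].
- If the $u_i(s)$ are $C^1$ curves in $L^2$ that are bounded in $L^\infty$, then so is $\Theta(u_1(s),\dots,u_n(s))$, and its derivative is given by the chain rule.

**Lemma 2.1.** *For $\psi\in\mathcal F_b$ and $0\le u\in\mathcal F_b$,*
$$
\mathcal E(e^{\psi}u,e^{-\psi}u)=\mathcal E(u,u)-Q(\psi;u).
$$
*Moreover, $Q(\theta\psi;u)\le\theta^2Q(\psi;u)$ for $0\le\theta\le1$.*

*Proof.* The chain rule gives
$$d\Gamma_c(e^\psi u,e^{-\psi}u)=d\Gamma_c(u,u)-u^2d\Gamma_c(\psi,\psi).$$
The integrand of the jump part is
$$u(x)^2+u(y)^2-2u(x)u(y)\cosh(\psi(x)-\psi(y)),$$
and that of the killing part is $u^2$. This proves the identity. The last assertion follows from the power series inequality
$$
\cosh(\theta z)-1\le\theta^2(\cosh z-1),\qquad 0\le\theta\le1. \tag{2.1}
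$$
∎

The next lemma is the key step.

**Lemma 2.2.** *Let $a,b\in\mathcal F_b$ be non-negative, let $\varepsilon>0$, and put $\psi=\frac12\log\frac{b+\varepsilon}{a+\varepsilon}$. Then $\psi\in\mathcal F_b$, and for $0\le u\in\mathcal F_b$,*
$$
\frac12\,\mathcal E\Big(a,\frac{u^2}{a+\varepsilon}\Big)+\frac12\,\mathcal E\Big(b,\frac{u^2}{b+\varepsilon}\Big)\le\mathcal E(u,u)-Q(\psi;u). \tag{2.2}
$$

*Proof.* Put $\alpha=\log(1+a/\varepsilon)$, $\beta=\log(1+b/\varepsilon)$ and $\chi=(\alpha+\beta)/2$. These functions belong to $\mathcal F_b$, and $\alpha=\chi-\psi$, $\beta=\chi+\psi$. We treat the three parts of (1.1) in turn.

*Local part.* By the chain rule,
$$d\Gamma_c\Big(a,\frac{u^2}{a+\varepsilon}\Big)=2u\,d\Gamma_c(\alpha,u)-u^2d\Gamma_c(\alpha,\alpha),$$
and likewise for $b$. So the local part of the left side of (2.2) is
$$
2\int u\,d\Gamma_c(\chi,u)-\int u^2d\Gamma_c(\chi,\chi)-\int u^2d\Gamma_c(\psi,\psi).
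$$
By the Cauchy–Schwarz inequality this is at most $\int d\Gamma_c(u,u)-\int u^2d\Gamma_c(\psi,\psi)$.

*Jump part.* Write $\Delta v=v(y)-v(x)$. Then
$$
\Delta a\cdot\Delta\Big(\frac{u^2}{a+\varepsilon}\Big)=u(x)^2+u(y)^2-u(x)^2e^{\Delta\alpha}-u(y)^2e^{-\Delta\alpha}.
$$
The average of this expression and the corresponding one for $b$ equals
$$
u(x)^2+u(y)^2-\big(u(x)^2e^{\Delta\chi}+u(y)^2e^{-\Delta\chi}\big)\cosh\Delta\psi .
$$
The expression in parentheses is at least $2u(x)u(y)$. Hence the average is at most
$$(\Delta u)^2-2u(x)u(y)(\cosh\Delta\psi-1).$$

*Killing part.* The integrand is $\frac12u^2\big(\frac a{a+\varepsilon}+\frac b{b+\varepsilon}\big)\le u^2$.

Adding the three bounds gives (2.2). ∎

## 3 Characterization of the semigroup

The two subsections prove the two inequalities in (1.5).

### 3.1 $\mathrm{PCS}\Longrightarrow$ upper bounds

**Lemma 3.1.** *If a weight $\psi$ on $[0,t]$ satisfies $\mathrm{PCS}$, then $\|e^{\psi_t}P_tf\|_2\le\|e^{\psi_0}f\|_2$ for all $0\le f\in L^2$.*

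*Proof.* By approximation we may assume that $f$ is bounded. Put $u_s=e^{\psi_s}P_sf$. This curve is continuous in $L^2$ on $[0,t]$ and $C^1$ on $(0,t)$. For $0<s<t$ we have $0\le u_s\in\mathcal F_b$, and Lemma 2.1 and (1.3) give
$$
\frac12\frac d{ds}\|u_s\|_2^2=\int u_s^2\,\partial_s\psi_s\,d\mu-\mathcal E(e^{-\psi_s}u_s,e^{\psi_s}u_s)\le0 .
$$
∎

By the Cauchy–Schwarz inequality, it follows that
$$\langle P_tf,g\rangle\le\|e^{\psi_0}f\|_2\|e^{-\psi_t}g\|_2 .$$

### 3.2 Upper bounds $\Longrightarrow\mathrm{PCS}$

*Proof of Theorem 1.4.* It remains to find nearly optimal weights. Let $f_n=f\wedge n$, $g_n=g\wedge n$ and $\varepsilon>0$. Define
$$
a_s=P_sf_n,\qquad b_s=P_{t-s}g_n,\qquad \psi_s=\frac12\log\frac{b_s+\varepsilon}{a_s+\varepsilon}.
$$
Then $\psi$ is a weight on $[0,t]$, and
$$
\partial_s\psi_s=\frac12\Big(\frac{-\mathcal La_s}{a_s+\varepsilon}+\frac{-\mathcal Lb_s}{b_s+\varepsilon}\Big).
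$$
Thus $\int u^2\partial_s\psi_s\,d\mu$ is exactly the left side of (2.2), with $a=a_s$ and $b=b_s$. So $\psi$ satisfies $\mathrm{PCS}$.

Split $M$ into $\{f\le n\}$ and $\{f>n\}$, and use $P_tg_n\le n$ on the second set. This gives
$$
\|e^{\psi_0}f\|_2^2=\int f^2\,\frac{P_tg_n+\varepsilon}{f_n+\varepsilon}\,d\mu
\le\langle f,P_tg\rangle+\int f^2\frac{\varepsilon}{f+\varepsilon}\,d\mu+\int_{\{f>n\}}f^2d\mu .
$$
The last two terms tend to zero as $\varepsilon\to0$ and $n\to\infty$, by dominated convergence. The same estimate holds for $\|e^{-\psi_t}g\|_2^2$ with $f$ and $g$ exchanged. Therefore the infimum in (1.5) is at most $\langle P_tf,g\rangle$. ∎

## 4 Implications of the characterization

### 4.1 Change of the form

*Proof of Theorem 1.3(1).* Assume only the hypotheses in Remark 1.5(iii), and put $\theta=1/\Lambda$. Since $\mathcal F=\mathcal F'$, the two form norms are equivalent and give the same quasi-continuous versions.

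Let $\psi$ satisfy $\mathrm{PCS}$ for $\mathcal E$. By Lemma 2.1,
$$Q'(\theta\psi_s;u)\le\Lambda\theta^2Q(\psi_s;u)=\theta Q(\psi_s;u).$$
Hence
$$
Q'(\theta\psi_s;u)+\int u^2\partial_s(\theta\psi_s)\,d\mu\le\theta\,\mathcal E(u,u)\le\mathcal E'(u,u),
$$
so $\theta\psi$ satisfies $\mathrm{PCS}$ for $\mathcal E'$.

Normalize so that $\|f\|_2=\|g\|_2=1$. Theorem 1.4 for $\mathcal E'$ and Jensen's inequality for the probability measures $f^2\mu$ and $g^2\mu$ give
$$
\langle P'_tf,g\rangle\le\|e^{\theta\psi_0}f\|_2\|e^{-\theta\psi_t}g\|_2\le\big(\|e^{\psi_0}f\|_2\|e^{-\psi_t}g\|_2\big)^\theta .
$$
Taking the infimum over $\psi$ and using Theorem 1.4 for $\mathcal E$, we obtain $H'\le H^{1/\Lambda}$. For $\Lambda$-comparable forms we may exchange $\mathcal E$ and $\mathcal E'$, which gives the lower bound. ∎

**Corollary 4.1.** *For every regular symmetric Dirichlet form and all $s,t>0$,*
$$
H(s;f,g)\le H(t;f,g)^{(s/t)\wedge(t/s)}. \tag{4.1}
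$$
*In particular, $t\mapsto t\log H(t)$ is non-increasing, and so has a limit as $t\to0$.*

*Proof.* Apply (1.4) at time $t$ to $\mathcal E'=(s/t)\mathcal E$. ∎

### 4.2 Change of the measure

Theorem 1.3(2) follows by combining part (1) with the next proposition.

**Proposition 4.2.** *Let $\mu'=m\mu$ with $\Lambda^{-1}\le m\le\Lambda$, and let $P_t'$ be the semigroup of the same form $\mathcal E$ on $L^2(M;\mu')$. Then $H'(t)\le6\Lambda^{5/2}H(t)^{1/(36\Lambda)}$.*

*Proof.* The generator of $P_t'$ is $\mathcal L'=m^{-1}\mathcal L$, with the same domain. Let $f,g$ have norm one in $L^2(M;\mu)$. The claim is trivial if $H(t)>e^{-1}$. Otherwise fix a finite $D\ge1$ with $H(t)\le e^{-D}$, and put
$$\lambda=\frac{D}{18\Lambda^2t},\qquad u=G_\lambda g.$$
We estimate $\langle f,P'_tu\rangle_{\mu'}$ from both sides.

Since
$$(\Lambda\lambda-\mathcal L')u=\Lambda\lambda u+(g-\lambda u)/m\ge g/\Lambda,$$
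we have $u\ge\Lambda^{-1}G'_{\Lambda\lambda}g$. By (4.1), $H'(t+s)\ge H'(t)^2$ for $0\le s\le t$. Therefore
$$
\langle f,P'_tu\rangle_{\mu'}\ge\Lambda^{-2}\int_0^te^{-\Lambda\lambda s}H'(t+s)\,ds\ge\Lambda^{-2}\,t\,e^{-\Lambda\lambda t}H'(t)^2. \tag{4.2}
$$

For the upper bound, put $v(\sigma)=e^{-\lambda\sigma}P_\sigma u$. Then $\dot v=(\mathcal L-\lambda)v=-e^{-\lambda\sigma}P_\sigma g\le0$. The function $w(s)=e^{\Lambda\lambda s}v(s/\Lambda)$ satisfies $w(0)=u$ and
$$
m\dot w-\mathcal Lw=e^{\Lambda\lambda s}\big[(m\Lambda-1)\lambda v-(1-m/\Lambda)\dot v\big]\ge0 .
$$
Duhamel's formula gives $P'_tu\le w(t)\le e^{\Lambda\lambda t}P_{t/\Lambda}u$.

By (4.1), $H(t/\Lambda+s)\le e^{-D/(6\Lambda)}$ for $0\le s\le3\Lambda t$. Using $H\le1$ for larger $s$, we obtain
$$
\langle f,P'_tu\rangle_{\mu'}\le\Lambda e^{\Lambda\lambda t}\int_0^\infty e^{-\lambda s}H(t/\Lambda+s)\,ds\le2\Lambda\lambda^{-1}e^{\Lambda\lambda t}e^{-D/(6\Lambda)}. \tag{4.3}
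$$
Together, (4.2) and (4.3) yield $H'(t)^2\le36\Lambda^5e^{-D/(18\Lambda)}$. Now let $D$ increase to $-\log H(t)$. ∎

### 4.3 Change of the space

*Proof of Theorem 1.6.* On $G_i$ we have $\mathcal F=\ell^2$ and
$$
\mathcal E_i(u,u)=\sum_{e}(\Delta_eu)^2,\qquad Q_i(\psi;u)=2\sum_{e=xy}u(x)u(y)(\cosh\Delta_e\psi-1),
$$
where the sums are over edges. Fix $A$ large, depending only on $N$ and $L$. All constants below depend only on $N$ and $L$.

For $x\in G_1$, let $\omega(x,\cdot)$ be the probability on $G_2$ proportional to $e^{-Ad_2(\pi x,\cdot)}$. The normalizing constant lies in $[1,2]$. The fibres of $\pi$ have bounded size and its image is $L$-dense, so
$$m(z):=\sum_x\omega(x,z)\asymp1 .$$
For a bounded $\chi\in\ell^2(G_2)$ and $0\le u\in\ell^2(G_1)$, put
$$
\psi(x)=\sum_z\omega(x,z)\chi(z),\qquad v(z)^2=\frac1{m(z)}\sum_x\omega(x,z)u(x)^2 .
$$

**(i)** We first show that
$$
\mathcal E_2(v,v)\le C_1\mathcal E_1(u,u). \tag{4.4}
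$$
For an edge $zw$ of $G_2$, choose $o\in G_1$ with $d_2(\pi o,z)\le L$. The triangle inequality in $\ell^2(\omega(\cdot,z)/m(z))$ gives
$$
(v(z)-u(o))^2\le C\sum_xe^{-Ad_1(x,o)/L}(u(x)-u(o))^2,
$$
and the same bound holds for $w$.

If $d_1(x,o)=n$, then $(u(x)-u(o))^2$ is at most $n$ times the sum of $(\Delta_eu)^2$ over the edges within distance $n$ of $o$. Each $o$ is chosen for boundedly many edges $zw$. Summing over $zw$ gives (4.4) with $C_1=C\sum_nnN^{2n}e^{-An/L}<\infty$.

**(ii)** Next we show that, for all sufficiently small $\theta>0$,
$$
Q_1(\theta\psi;u)\le C_2\theta^2Q_2(\chi;v). \tag{4.5}
$$
For an edge $e$ of $G_2$, put $\omega_x(e)=e^{-Ad_2(\pi x,e)}$. Then $\sum_e\omega_x(e)\le C$.

Join $\pi x$ to each $z\in G_2$ by a geodesic. Suppose $e$ is at distance $n$ from $\pi x$. The vertices $z$ whose geodesic contains $e$ have total $\omega(x,\cdot)$-mass at most
$$\sum_{j\ge0}N^je^{-A(n+1+j)}\le C\omega_x(e).$$
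Hence $|\psi(x)-\chi(\pi x)|\le C\sum_e\omega_x(e)|\Delta_e\chi|$.

For an edge $xy$ of $G_1$ we have $d_2(\pi x,\pi y)\le2L$ and $\omega_y\asymp\omega_x$. It follows that
$$
|\psi(x)-\psi(y)|\le C\sum_e\omega_x(e)|\Delta_e\chi| .
$$
By Jensen's inequality and (2.1), for small $\theta$,
$$
\cosh\big(\theta(\psi(x)-\psi(y))\big)-1\le C\theta^2\sum_e\omega_x(e)(\cosh\Delta_e\chi-1).
$$
Finally, for $e=zw$,
$$
\sum_{xy}u(x)u(y)\omega_x(e)\le C\sum_xu(x)^2\omega_x(e)\le C\min\{v(z)^2,v(w)^2\}\le Cv(z)v(w).
$$
This proves (4.5).

**(iii)** Let $\widetilde P_t$ be the semigroup of $\mathcal E_2$ on $\ell^2(m)$, and let $\chi_s$ be a weight on $[0,t]$ satisfying $\mathrm{PCS}$ for it. The corresponding $\psi_s$ is a weight on $G_1$, and
$$\sum_xu^2\,\partial_s\psi_s=\sum_zm\,v^2\,\partial_s\chi_s .$$
Fix $\theta$ so small that (4.5) holds and $C_1C_2\theta^2\le1$. Put $\kappa=C_2\theta$. By (4.5), $\mathrm{PCS}$ for $\chi$, and (4.4),
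$$
Q_1(\theta\psi_{\kappa s};u)+\sum_xu^2\,\partial_s(\theta\psi_{\kappa s})\le C_2\theta^2\mathcal E_2(v,v)\le\mathcal E_1(u,u).
$$
Thus $s\mapsto\theta\psi_{\kappa s}$ satisfies $\mathrm{PCS}$ on $[0,t/\kappa]$.

Put $f_x=(\omega(x,\cdot)/m)^{1/2}$, a unit vector in $\ell^2(m)$. Theorem 1.4 and Jensen's inequality give
$$
p_1(t/\kappa,x,y)\le e^{\theta(\psi_0(x)-\psi_t(y))}\le\big(\|e^{\chi_0}f_x\|_{\ell^2(m)}\|e^{-\chi_t}f_y\|_{\ell^2(m)}\big)^\theta .
$$
Taking the infimum over $\chi$ yields $p_1(t/\kappa,x,y)\le\langle\widetilde P_tf_x,f_y\rangle_m^\theta$. By (4.1) and Proposition 4.2, there is $\theta_1>0$ such that
$$
p_1(t,x,y)\le C\Big(\sum_{z,w}f_x(z)\,p_2(t,z,w)\,f_y(w)\Big)^{\theta_1}. \tag{4.6}
$$

**(iv)** It remains to remove the averaging in (4.6). Put $q=p_2(t,\pi x,\pi y)$, and let $n=d_2(\pi x,z)+d_2(\pi y,w)$.

Since $p_2(1,\cdot,\cdot)\ge e^{-N}$ on edges, (4.1) gives
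$$
p_2(t,z,w)\le e^{Nn}p_2(t+n,\pi x,\pi y)\le e^{Nn}q^{1/2}\qquad\text{if }n\le t .
$$
Also $f_x(z)f_y(w)\le Ce^{-An/2}$, and at most $(n+1)N^n$ pairs $(z,w)$ have a given $n$. So the sum in (4.6) is at most $C(q^{1/2}+e^{-t})$.

Expanding $e^{t\mathcal L}=e^{-Nt}e^{t(\mathcal L+N)}$ shows that, for two vertices at distance $j$,
$$
e^{-Nt}(t/j)^j\le p_i(t,\cdot,\cdot)\le(eNt/j)^j, \tag{4.7}
$$
where both powers are read as $1$ if $j=0$. Let $j=d_2(\pi x,\pi y)$ and $K=(2eNL)^2$.

- If $j\le Kt$, then $q\ge e^{-Ct}$ by (4.7). The upper bound of the theorem follows from (4.6).
- If $j>Kt$, then $d_1(x,y)\ge j/(2L)$. Now (4.7) gives $p_1(t,x,y)\le(t/j)^{j/(4L)}$ and $q\ge(t/j)^{2j}$, so $p_1(t,x,y)\le q^{1/(8L)}$.

For the lower bound, apply the upper bound to a rough inverse of $\pi$. This gives $q\le Cp_1(t,x',y')^{\theta_2}$, with $x',y'$ at bounded distance from $x,y$. For $t\ge1$, (4.7) and (4.1) give
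$$p_1(t,x',y')\le Cp_1(t+2,x,y)\le Cp_1(t,x,y)^{1/3}.$$
∎

## 5 Consequences of $\mathrm{PHI}(\phi)$

In this section (1.6) holds, and $\mathcal E$ is a pure jump form satisfying $\mathrm{PHI}(\phi)$. We use the properties in Theorem 7.1. By $\mathrm{NDL}(\phi)$ and continuity,
$$
p(t,x,y)\ge\frac c{V(x,\phi^{-1}(t))}\qquad\text{if }d(x,y)<\varepsilon\phi^{-1}(t). \tag{5.1}
$$
By (1.6) and $\mathrm J_{\phi,\le}$, for each $\kappa\ge1$ there is $c_\kappa\ge1$ such that, on non-negative functions,
$$
S_\rho\le T_\rho\le c_\kappa T_R\qquad\text{if }\rho\le R\le\kappa\rho. \tag{5.2}
$$

### 5.1 $\mathrm{PHI}(\phi)\Longrightarrow$ the lower bound in $\mathrm{HK}(\phi,J)$

Fix $A\ge2$ such that $\varepsilon\phi^{-1}(A\phi(\rho))\ge\rho$ for all $\rho>0$.

**Lemma 5.1.** *There is $C_*\ge1$ such that $T_\rho f\le C_*P_{A\phi(\rho)}f$ a.e., for all $\rho>0$ and $f\ge0$.*

*Proof.* We compare kernels. Put $t=A\phi(\rho)$. For $d(x,y)<\rho$ the required bound is (5.1).

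Suppose $d(x,y)\ge\rho$. Put $B=B(x,\rho/2)$ and $s_1=\phi(\varepsilon\rho/2)\le t/2$. Choose $\eta\in(0,1/4)$, independent of $\rho$, such that $\eta\rho\le\varepsilon\phi^{-1}(s_1/2)$. The strong Markov property at the exit time from $B$ and (7.1) give, for almost all $x,y$,
$$
p(t,x,y)\ge\int_{s_1/2}^{s_1}\int_{B(x,\eta\rho)}\int_{B(y,\eta\rho)}p^B(s,x,z)J(z,w)p(t-s,w,y)\,\mu(dw)\mu(dz)\,ds .
$$
By $\mathrm{NDL}(\phi)$ and (5.1), this is at least $c\phi(\rho)$ times the mean of $J$ over $B(x,\eta\rho)\times B(y,\eta\rho)$. Applying $\mathrm{UJS}$ once in each variable shows that this mean is at least $cJ(x,y)$. ∎

It follows that $(T_{\phi^{-1}(t/n)})^n\le C_*^nP_{At}$. Let $\delta\le1/C_*$. For almost all $x$,
$$
\Phi_\delta(t,x,y)\le\frac{P_{At}\mathbf 1_{B(y,\phi^{-1}(t))}(x)}{V(y,\phi^{-1}(t))}\le Cp(2At,x,y),
$$
where the last step uses (5.1) and the semigroup property. This is the lower bound in (1.7).

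### 5.2 $\mathrm{PHI}(\phi)\Longrightarrow$ the upper bound in $\mathrm{HK}(\phi,J)$

We cut a path at its successive exits from balls, and choose the radius according to the path. The first lemma estimates one exit.

**Lemma 5.2.** *There is $c_0$ with the following property. Let $z\in M_0$, $\rho>0$, $N\ge1$ and $\lambda=N/\phi(\rho)$, and let $\tau$ be the exit time from $B(z,\rho)$. Then for every Borel $f\ge0$,*
$$
\mathbb E^ze^{-\lambda\tau}\le\frac{c_0}N,\qquad \mathbb E^z\big[e^{-\lambda\tau}S_\rho f(X_\tau)\big]\le\frac{c_0}N\,S_\rho T_{5\rho}^3f(z). \tag{5.3}
$$

*Proof.* The first bound follows by integrating (7.2). For the second, we split according to whether $X_\tau\in B(z,3\rho)$.

Put $a=V(z,\rho)^{-1}\int_{B(z,4\rho)}f\,d\mu$. On $B(z,3\rho)$ we have $S_\rho f\le Ca$, so the event $\{X_\tau\in B(z,3\rho)\}$ contributes at most $Ca/N$. On $B(z,\rho)$ we have $S_{5\rho}f\ge ca$ and $S_{5\rho}\mathbf 1_{B(z,\rho)}\ge c$. Hence $a\le CT_{5\rho}^3f$ on $B(z,\rho)$.

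For almost all $z'\in B(z,\rho)$ and $w\notin B(z,3\rho)$, $\mathrm{UJS}$ gives
$$
J(z',w)\le\frac C{V(z,\rho)}\int_{B(z,2\rho)}J(z'',w)\,\mu(dz'').
$$
The process spends no time in $\mu$-null sets. So by (7.1), the event $\{X_\tau\notin B(z,3\rho)\}$ contributes at most
$$
\frac C{\lambda\phi(\rho)V(z,\rho)}\int_{B(z,2\rho)}T_\rho S_\rho f\,d\mu .
$$
By (5.2), this is at most $CN^{-1}T^3_{5\rho}f(z_1)$ for every $z_1\in B(z,\rho)$. Add the two contributions and average over $z_1$. ∎

**Proposition 5.3.** *For each $\delta\in(0,1]$ there are $C,K$ such that for $0<s\le t$, $r=\phi^{-1}(t)$, $x\in M_0$ and $y\in M$,*
$$
\mathbb P^x(X_s\in B(y,r))\le CV(y,r)\,\Phi_\delta(Kt,x,y).
$$

*Proof.* **(i) Constants.** Fix $c_\phi\ge1$ with $\phi(2\rho)\le c_\phi\phi(\rho)$. Fix $\kappa\ge8$ with $\phi(\kappa\rho)\ge2c_\phi^4\phi(\rho)$. Choose $N\ge1$ with $N\ge ec_0(c_\kappa/\delta)^3$, and set
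$$L=2c_\phi N,\qquad K=4Lc_\phi^3 .$$
Put $\rho_j=2^{-j}r$ and $n_j=t/\phi(\rho_j)$. Then $n_0=1$, $n_j\le c_\phi n_{j-1}$, and $n_j$ grows at least geometrically.

**(ii) A fixed scale.** For fixed $j$, put $\sigma_0=0$, and let $\sigma_{m+1}$ be the first exit time from $B(X_{\sigma_m},\rho_j)$ after $\sigma_m$. Let $m_j=\max\{m:\sigma_m\le s\}$.

On the event $\{m_j=m,\ X_s\in B(y,r)\}$ we have $X_{\sigma_m}\in B(y,2r)$, and so $S_{\rho_j}\mathbf 1_{B(y,3r)}(X_{\sigma_m})=1$. Iterating (5.3) by the strong Markov property gives
$$
\mathbb P^x(m_j=m,\ X_s\in B(y,r))\le e^{Nn_j}\Big(\frac{c_0}N\Big)^mS_{\rho_j}T_{5\rho_j}^{3m}\mathbf 1_{B(y,3r)}(x). \tag{5.4}
$$
In the same way, $\mathbb P^x(m_j\ge m)\le e^{Nn_j-m}$.

**(iii) Choice of the scale.** The last bound shows that, almost surely, there is a first index $j$ with $m_j\le Ln_j$.

The sequence $m_j$ is non-decreasing. Indeed, positions at consecutive exit times of scale $\rho_{j-1}$ are at least $2\rho_j$ apart. They cannot lie in one open ball of radius $\rho_j$, so an exit of scale $\rho_j$ occurs between them.

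If the first index is $j\ge1$, we therefore have $m_j\ge m_{j-1}>Ln_{j-1}\ge2Nn_j$. So it suffices to sum (5.4) over the two families
$$
j=0,\quad 0\le m\le L;\qquad\qquad j\ge1,\quad 2Nn_j\le m\le Ln_j .
$$

**(iv) Summation.** For such a pair $(j,m)$, put $n=3m+1$ and $R=\phi^{-1}(Kt/n)$. Since $n\le4Ln_j$, we have $\phi(R)\ge c_\phi^3\phi(\rho_j)$, and hence $R\ge8\rho_j$.

If $j\ge1$, then also $n\ge6Nn_j$. So $\phi(R)\le2c_\phi^4\phi(\rho_j)$ and $R\le\kappa\rho_j$. By (5.2) and the choice of $N$, the right side of (5.4) is at most
$$
\frac{c_\kappa}\delta\,e^{Nn_j-m}\,\delta^nT_R^n\mathbf 1_{B(y,3r)}(x)\le Ce^{Nn_j-m}V(y,r)\Phi_\delta(Kt,x,y).
$$
Here we used $3r\le\phi^{-1}(Kt)\le Cr$. The sum of $e^{Nn_j-m}$ over the second family is at most $2\sum_je^{-Nn_j}\le C$.

In the first family there are boundedly many terms, with $n\le4L$ and $8r\le R\le Cr$. By (5.2), with a constant now depending on $K$, each term is at most $CV(y,r)\Phi_\delta(Kt,x,y)$. ∎

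*Proof of Theorem 1.9.* Only the upper bound remains. Put $R=\phi^{-1}(t)/C_2$. Apply $\mathrm{PHI}(\phi)$ to the continuous caloric function $p(\cdot,x,\cdot)$, in a cylinder centred at $y$ with $t_0>0$ and $(t,y)\in Q_-$. We obtain a time $s\le Ct$ such that
$$
p(t,x,y)\le C_6\inf_{w\in B(y,R)}p(s,x,w)\le\frac{C_6}{V(y,R)}\,\mathbb P^x(X_s\in B(y,R)).
$$
Choose a constant $A_0$ with $s\le A_0t$ and $R\le\phi^{-1}(A_0t)$. Proposition 5.3, with $A_0t$ in place of $t$, completes the proof. ∎

### 5.3 $\mathrm{HK}(\phi,J)\Longrightarrow$ comparison of heat kernels

*Proof of Corollary 1.10.* (1) Suppose $J'\le\Lambda J$, with $\Lambda\ge1$. Then $T'_r\le\Lambda T_r$, so $\Phi'_{\delta/\Lambda}\le\Phi_\delta$. For small $\delta$, use the upper bound in (1.7) for $\mathcal E'$ with parameter $\delta/\Lambda$, and the lower bound for $\mathcal E$ with parameter $\delta$. This gives (b) for almost all $x$, and for all $x$ by continuity.

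Conversely, as $t\to0$ the measures $t^{-1}p(t,x,y)\mu(dx)\mu(dy)$ converge vaguely to $2J$ off the diagonal; see the proof of [CKW1, Proposition 3.3]. The same holds for $\mathcal E'$. So (b) implies $J'\le CKJ$.

(2) By Theorem 7.1, $\mathcal E'$ satisfies $\mathrm{PHI}(\phi)$. Apply (1) in both directions. The time constant in the proof of (1) can be enlarged, since the final inequality of Section 5.1 holds with $2A$ replaced by any larger constant. So one $K$ serves for both directions. ∎

## 6 Applications and Example

### 6.1 Applications

A Harnack inequality at unit scale makes Theorem 1.3 pointwise, without any restriction on the geometry at large scales.

**Corollary 6.1.** *Let $(M,\mathsf g)$ be a complete connected Riemannian manifold with Ricci curvature bounded below. Let $\mathsf g'$ be a Riemannian metric with $\Lambda^{-1}\mathsf g\le\mathsf g'\le\Lambda\mathsf g$. Put*
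$$
h(t,x,y)=p(t,x,y)\sqrt{V(x,1)V(y,1)},\qquad h'(t,x,y)=p'(t,x,y)\sqrt{V(x,1)V(y,1)}.
$$
*Then there are $C,\theta>0$ such that $C^{-1}h^{1/\theta}\le h'\le Ch^\theta$ for all $t\ge1$ and $x,y\in M$.*

*Proof.* By the local Harnack inequality for uniformly elliptic operators [SC2], both kernels satisfy
$$p(s,x,y)\le Cp(s+\tfrac12,x',y')\qquad\text{for }s\ge\tfrac12,\ \ d(x,x')\le1,\ \ d(y,y')\le1 .$$
Take $f=\mathbf 1_{B(x,1)}$ and $g=\mathbf 1_{B(y,1)}$. Theorem 1.3(2) and (4.1) give
$$
h'(t,x,y)\le CH'(t+\tfrac12)\le CH(t+\tfrac12)^{\theta_0}\le CH(t-\tfrac12)^{\theta_0/3}\le Ch(t,x,y)^{\theta_0/3}.
$$
The other bound follows by exchanging the two kernels. ∎

In particular, the conclusion holds for pairs of metrics that differ in their Liouville properties.

### 6.2 Counterexample

**Example 6.2** ($\mathrm{PI}(\phi)+\mathrm J_{\phi,\le}+\mathrm{CSJ}(\phi)$ does not imply (1.8))**.** Let $M=\mathbb R^3$ and $\phi(r)=r\vee r^2$. For $i\ge1$, put $B_i=B(4^ie_1,1)$ and $a_i=4^{-5i}$. Define
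$$
J_0(x,y)=\frac{\mathbf 1_{\{|x-y|\le1\}}}{|x-y|^4},\qquad J_1=\sum_{i\ge1}a_i\big(\mathbf 1_{B_i\times B_{i+1}}+\mathbf 1_{B_{i+1}\times B_i}\big).
$$
Let $J=J_0+J_1$ and $J'=J_0+2J_1$. The two forms, with domain $H^{1/2}(\mathbb R^3)$, are $2$-comparable.

Both satisfy $\mathrm J_{\phi,\le}$. The inequality $\mathrm{PI}(\phi)$ holds already for $J_0$: directly for $r\le1/2$, and by chaining along segments for larger $r$. Lipschitz cut-off functions give $\mathrm{CSJ}(\phi)$, because
$$\int\big(1\wedge r^{-2}|x-y|^2\big)J'(x,y)\,dy\le C/\phi(r).$$

We show that nevertheless no bound $p'(t,\cdot,\cdot)\le Cp(Kt,\cdot,\cdot)$ holds for all $t$. Such a bound would give $G'_\lambda\le CG_{\lambda/K}$ for all $\lambda>0$.

The Lévy process $X^0$ with kernel $J_0$ is transient. So $\gamma(\lambda)=\langle G^0_\lambda\mathbf 1_{B_1},\mathbf 1_{B_1}\rangle$ increases to a finite limit $\gamma$ as $\lambda\downarrow0$. Fix $\lambda$ with $\gamma(\lambda)>3\gamma/4$, and put $\nu=\lambda/K$. For large $n$, set
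$$
y_i=\langle\mathbf 1_{B_i},G_\nu\mathbf 1_{B_{2n}}\rangle,\qquad y_i'=\langle\mathbf 1_{B_i},G'_\lambda\mathbf 1_{B_{2n}}\rangle .
$$

*Upper bound for $y_n$.* Let $n\le i<2n$ and $D_i=B(0,2\cdot4^i)$. The only jumps of length greater than one that leave $D_i$ go from $B_i$ to $B_{i+1}$. The strong Markov property at the exit from $D_i$ and (7.1) give
$$
y_i=2a_i\langle\mathbf 1_{B_i},G_\nu^{D_i}\mathbf 1_{B_i}\rangle\,y_{i+1}+\epsilon_i, \tag{6.1}
$$
where $\epsilon_i\ge0$ is the contribution of all other exits.

Before any other exit, the process first reaches $\{|x|\ge\frac32 4^i\}$ at some point $w$, and then leaves $B(w,4^i/4)$. This ball meets no $B_j$, so inside it the process evolves as $X^0$. Leaving it requires at least $c4^i$ successive exits from unit balls, and each multiplies the expected discount factor by a fixed number less than one. Hence $\epsilon_i\le Ce^{-c4^i}$.

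Since $J\ge J_0$, the inner product in (6.1) is at most $\gamma$. Also $\prod_{i=n}^{2n-1}a_i\ge4^{-10n^2}$, so the errors are negligible when we iterate. We obtain
$$
y_n\le C\prod_{i=n}^{2n-1}(2\gamma a_i).
$$

*Lower bound for $y'_n$.* For $J'$, formula (6.1) holds with $4a_i$ and $\lambda$ in place of $2a_i$ and $\nu$. In $B(4^ie_1,4^i/2)$ the process agrees with $X^0$ until its first long jump, and the rate of long jumps tends to zero as $i\to\infty$. So the lower limit of the corresponding inner products is at least $\gamma(\lambda)>3\gamma/4$. The same applies to $y'_{2n}$. Thus, for large $n$,
$$
y_n'\ge c\prod_{i=n}^{2n-1}(3\gamma a_i).
$$

Hence $y'_n/y_n\ge c(3/2)^n\to\infty$, which contradicts $G'_\lambda\le CG_\nu$.

## 7 Appendix

### 7.1 The Lévy system formula

Suppose $J$ has a density. With the normalization (1.1), the following holds for $x\in M_0$, every stopping time $\tau$, and every Borel $F\ge0$ that vanishes on the diagonal (see [CKW1, Lemma 7.1] and [FOT, Section 5.3]):
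$$
\mathbb E^x\sum_{s\le\tau}F(s,X_{s-},X_s)=2\,\mathbb E^x\int_0^\tau\!\!\int F(s,X_s,y)J(X_s,y)\,\mu(dy)\,ds. \tag{7.1}
$$

### 7.2 Some results related to $\mathrm{PHI}(\phi)$

We use the following conditions. The first two include the existence of a density for $J$.

- $\mathrm J_{\phi,\le}$: we have $J(x,y)\le C/\big(V(x,d(x,y))\phi(d(x,y))\big)$.
- $\mathrm{UJS}$: for almost all $x,y$ and all $0<r\le d(x,y)/2$,
$$J(x,y)\le \frac{C}{V(x,r)}\int_{B(x,r)}J(z,y)\,\mu(dz).$$
- $\mathrm{NDL}(\phi)$: there are $c>0$ and $\varepsilon\in(0,1)$ such that, for $B=B(x_0,r)$ and $0<t\le\phi(\varepsilon r)$, the Dirichlet heat kernel satisfies
$$p^B(t,x,y)\ge \frac c{V(x_0,\phi^{-1}(t))},\qquad x,y\in B(x_0,\varepsilon\phi^{-1}(t))\cap M_0 .$$

The Poincaré inequality $\mathrm{PI}(\phi)$ and the condition $\mathrm{CSJ}(\phi)$ are those of [CKW1, Definitions 7.5 and 1.5].

**Theorem 7.1** ([CKW2, Theorem 1.20])**.** *Assume (1.6). For a pure jump form,*
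$$
\mathrm{PHI}(\phi)\iff\mathrm{NDL}(\phi)+\mathrm{UJS}\iff\mathrm{PI}(\phi)+\mathrm J_{\phi,\le}+\mathrm{CSJ}(\phi)+\mathrm{UJS}.
$$
*In particular, $\mathrm{PHI}(\phi)$ passes to $\Lambda$-comparable forms. It also implies the upper bound in (1.2) and the Hölder continuity of bounded caloric functions.*

Consequently, under $\mathrm{PHI}(\phi)$ the heat kernel has a continuous version. By [CKW1, Proposition 3.1 and Lemma 2.7], the process is conservative and
$$
\mathbb P^x(\tau_{B(x,r)}\le t)\le Ct/\phi(r),\qquad x\in M_0,\quad r,t>0. \tag{7.2}
$$
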